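# Decoding Reed–Solomon and binary BCH codes beyond the Johnson radius in small characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wu's algorithm list decodes Reed–Solomon codes up to the Johnson radius and binary BCH codes up to the binary Johnson radius. For explicit ranges of the relative distance, we exceed both radii by a constant fraction of the block length, in polynomial time and with constant list size. The Reed–Solomon result allows arbitrary evaluation points and applies in every characteristic, including two. It answers a question of Alrabiah, Goyal and Guruswami. The binary result also covers Goppa codes.

## 1. Introduction

### 1.1 Known results

A Reed–Solomon (RS) code of length $n$, distance $d$ and rate $R$ has relative Johnson radius $1-\sqrt{1-d/n}\approx1-\sqrt R$. Guruswami and Sudan [2] decode up to this radius in polynomial time. Wu [1] reaches it by rational curve fitting. For binary BCH codes of designed distance $d$, Wu reaches the binary Johnson radius $\frac12(1-\sqrt{1-2d/n})$. His lists have constant size at any fixed gap below these radii. Later work gives the following.

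* **Binary codes.** The binary Johnson radius was also reached for Goppa codes [3, 4]. To my knowledge it is still the best general polynomial-time radius in terms of $n$ and $d$, apart from the few extra errors gained by guessing positions.
* **Large characteristic.** Brakensiek, Chen, Putterman, Zhang and Zheng [5] decode RS codes over prime fields up to capacity, with polynomial lists; see also [6, 7]. Dao, Kominers and Thaler, and also Gabizon, obtain list size $O(n)$ somewhat beyond the Johnson radius (see the account in [8]). These results need large characteristic.
* **Special evaluation points.** Constant list size beyond the Johnson radius is known for generic, random or specially constructed evaluation points; see the survey in [9].
* **Lower bounds.** Let $Q$ be a power of the characteristic. At the rates $Q^{-2}$ and $(1-1/Q)^2$, Alrabiah, Goyal and Guruswami [9] construct superpolynomial lists at relative distance $o(1)$ beyond the Johnson radius; see also [10]. They leave open whether this happens at every rate.

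### 1.2 New results

Put $I_3=[\frac13,\frac12]$ and $I_e=[\frac1e,\frac1e+\frac1{e^2}]$ for $e\ge4$. For a prime $p$ define

$$\mathcal E_p=\{0,\tfrac12\}\ \cup\bigcup_{e\ge3,\ p\mid e}I_e\ \cup\ J_p,\qquad J_p=\begin{cases}[\frac12,1]&p=2,3,\\ [1-\frac1p-\frac1{p^2},\,1]&p\ge5.\end{cases}$$

In both theorems, $c$ is an absolute constant.

**Theorem 1.** Consider a (generalized) RS code of length $n$ and distance $d$, with arbitrary evaluation points, over a field $\mathbb F_q$ of characteristic $p$. Let $\rho=1-\sqrt{1-d/n}$ and $0<\theta\le\operatorname{dist}(\rho,\mathcal E_p)$. Put $\varepsilon=\theta^c$ and assume $n\ge1/\varepsilon$.

Then every word has at most $1/\varepsilon$ codewords within distance $(\rho+\varepsilon)n$. They can be found in Las Vegas time $\operatorname{poly}(n,\log q)$, or in deterministic time $\operatorname{poly}(n,p,\log q)$.

Here are some cases of the theorem.

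* In characteristic two it covers the rates in $(0.25,0.472)$, $(0.563,0.648)$, $(0.695,0.738)$, and infinitely many further intervals approaching $1$.
* It covers rate $1/2$ in every odd characteristic. The set $\mathcal E_p$ has measure $O(1/p)$.
* It covers all rates in $(4/9,\,121/256)$ over **all** finite fields, with $\varepsilon$ independent of the field. So the question of [9] has a negative answer.
* Over prime fields it lowers the list bound just beyond the Johnson radius from $O(n)$ to $O(1)$.

For the binary result, let $q$ be even and let $\alpha_1,\dots,\alpha_n\in\mathbb F_q$ be distinct. Let $g\in\mathbb F_q[x]$ have degree $r$ and no root among the $\alpha_i$. The code

$$\Gamma=\Big\{(c_i)\in\mathbb F_2^n:\ \sum_i\frac{c_i}{x-\alpha_i}\equiv0\pmod{g^2}\Big\}$$

has designed distance $d=2r+1$. Narrow-sense binary BCH codes are the case $g=x^r$, $\alpha_i=\alpha^{-i}$. Squarefree $g$ gives the classical binary Goppa codes. Define

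$$\mathcal B_0=\{0\}\cup\Big[\frac{3-\sqrt3}6,1\Big],\qquad \mathcal B=\mathcal B_0\cup\bigcup_{j\ge3}\Big\{\rho:\ 2j-1\le\frac1\rho\le2j+\frac1{j-1}\Big\}.$$

**Theorem 2.** Let $d<n/3$ and $\rho=\frac12(1-\sqrt{1-2d/n})$. Let $(y_i)$ be a received word, let $\theta>0$, put $\varepsilon=\theta^c$, and assume $n\ge1/\varepsilon$. Suppose that one of the following holds.

(a) $\theta\le\operatorname{dist}(\rho,\mathcal B)$.

(b) $\theta\le\operatorname{dist}(\rho,\mathcal B_0)$, and the key equation $\Lambda'\equiv\Lambda\sum_i y_i/(x-\alpha_i)\pmod{g^2}$ has no nonzero solution of degree at most $(d-\rho^2n)/2$.

Then at most $1/\varepsilon$ codewords of $\Gamma$ lie within distance $(\rho+\varepsilon)n$ of $(y_i)$. They can be found in deterministic time $\operatorname{poly}(n,\log q)$.

Part (a) holds for every received word, and covers asymptotically half of all distances as $d/n\to0$. In the constant-rate regime $d=\Theta(n/\log n)$, it gains $n/(\log n)^{O(1)}$ errors over Wu's radius. Part (b) covers every relative distance below $1/3$, under a linear-algebra condition on the received word.

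**Limitations.** The gain $\varepsilon$ is small, and I have optimized neither it nor the running time. Over prime fields the radius of [5] is much larger, so only the list size is new there. Some exceptional set is necessary. For Theorem 1 this follows from [9], at $\rho=p^{-j}$ and $\rho=1-p^{-j}$. For Theorem 2(a) see the remark in Section 7. I do not know whether whole intervals must be excluded.

### 1.3 Method

Wu's curve-fitting problem asks for sections of a rational surface. We interpolate first-order differential equations satisfied by these sections. This is the hidden-derivative idea of [5], in the form of Bogomolov's symmetric differentials [11].

In small characteristic such an equation can have exponentially many solutions, so we do not try to solve it. Instead, we use its singular points and its tangency curve as new interpolation data. This finds all nearby codewords unless the equation satisfies rigid numerical conditions. Those conditions force $\rho$ into the exceptional set.

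The proofs use standard surface theory [12, Ch. V and App. A]. The foliation formulas are classical [13], and we derive the ones we need in arbitrary characteristic.

## 2. Curve fitting on a surface

Write $\mathbb F=\mathbb F_q$. Let $X\to\mathbb P^1$ be the ruled surface of lines in a bundle $\mathcal O(a_1)\oplus\mathcal O(a_2)$, where $l=|a_1-a_2|\le n$. Let $x$ be the base coordinate and $y$ a fibre coordinate. Let $O_1,\dots,O_n\in X(\mathbb F)$ lie over distinct points $\alpha_i\in\mathbb F$, and let $S$ be the blow-up of $X$ at the $O_i$.

Write $\Omega$ for the cotangent bundle of $S$, $K$ for the canonical class and $F$ for the fibre class. Then $K^2=8-n$, $c_2(\Omega)=n+4$ and $\chi(\mathcal O_S)=1$.

The fibre over $\alpha_i$ is $E_i+E_i'$, where $E_i$ is the exceptional curve. The two components meet at a point, which we call a *node*. In local coordinates there, $x-\alpha_i=uv$. Hence the zero scheme of $dx:\mathcal O(-2F)\to\Omega$ consists of the $n$ reduced nodes.

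Apart from $y=\infty$, the sections of $S\to\mathbb P^1$ are the graphs of the functions $f\in\mathbb F(x)$. Components of divisors are taken over $\mathbb F$. A component is *vertical* if it lies in a fibre, and *horizontal* otherwise.

### Coordinates on divisor classes

Let $H$ be the rational class pulled back from $X$ with $H^2=0$ and $HF=1$. Then $H+\frac l2F$ is nef and $K=-2H-2F+\sum E_i$. Fix $m\in[\theta,1-\theta]$ and put

$$\kappa=m(1-m)n,\qquad\gamma=H+\tfrac12m^2nF-m\sum_iE_i.$$

Thus $\gamma^2=0$, $\gamma F=1$, $\gamma E_i=m$ and $\gamma E_i'=1-m$. The class $\gamma+2nF$ is nef: it is $H+\frac l2F$ plus an effective vertical divisor, and it is positive on vertical curves.

For a class $Z$ define

$$e(Z)=ZF,\qquad h(Z)=Z\gamma,\qquad\beta_i(Z)=m\,e(Z)-ZE_i.$$

We call $e(Z)$ the *degree* of $Z$. The classes $E_i-mF$ have square $-1$ and are orthogonal to each other, to $\gamma$ and to $F$. Therefore

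$$ZZ'=e(Z)h(Z')+h(Z)e(Z')-\sum_i\beta_i(Z)\beta_i(Z').\tag{1}$$

For the canonical class,

$$e(K)=-2,\qquad h(K)=\kappa-2,\qquad\beta_i(K)=1-2m.\tag{2}$$

Suppose a section of $X$ has self-intersection $k$ and passes through exactly $t$ of the $O_i$. Its strict transform $C$ satisfies $|\beta_i(C)|\le1$ and

$$h(C)=\tfrac12(k+m^2n)-mt.\tag{3}$$

A *target* is a section $C$ with $h(C)\le\varepsilon n$. In both applications, every nearby codeword gives a target.

### Conventions on size

Both theorems have $\theta\le1/4$. Put $\eta=\theta^{c/3}$, so that $\varepsilon=\eta^3$.

* A number is *bounded* if its absolute value is at most $\theta^{-O(1)}$.
* A class $Z$ is *bounded* if $e(Z)$, $h(Z)/n$ and all $\beta_i(Z)$ are bounded.
* A polynomial is *bounded* if $\deg_y$ and $(\deg_x)/n$ are bounded.
* A number is *negligible* if its absolute value is at most $\eta^{\Omega(1)}\theta^{-O(1)}$. For example, $1/n$ is negligible.

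We write $\approx$ and $\lesssim$ for equality and inequality up to a negligible additive error. All implied constants are absolute and independent of $c$. We choose $c$ last, so large that each negligible quantity below is smaller than any quantity $\theta^{O(1)}$ with which it is compared.

To *capture* a set of sections is to compute an effective divisor of degree at most $\eta^{-2}\theta^{-O(1)}$ that contains them. We will capture all targets using $O(1)$ divisors, so there are at most $1/\varepsilon$ targets. The decoder factors these divisors and tests each section among their components. We regard $y=\infty$ as captured from the start.

### Computation

Global sections of the sheaves below are tuples of polynomials in $x,y$ of degree $n^{O(1)}$. The surface $S$ has $O(n)$ explicit charts of the form $\operatorname{Spec}\mathbb F[u,v,1/\psi]$. On each chart, every condition we impose is an ideal-membership condition in three variables. With a fixed number of variables, ideal membership has certificates of polynomial degree [14]. So each space of sections is found by linear algebra of polynomial size.

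The remaining operations are gcds, resultants and factorization in at most three variables. Factorization takes Las Vegas time $\operatorname{poly}(n,\log q)$, or deterministic time $\operatorname{poly}(n,p,\log q)$ [15, 16]. This gives the stated running times.

## 3. Two interpolation steps

The first lemma is weighted interpolation in the style of [2, 17]. Write $|Y|$ for the length of a finite scheme $Y$.

**Lemma 3.** Let $Z$ be a bounded class. Let $Y\subset S$ be a finite, possibly empty, subscheme that is locally defined by two equations, with $|Y|/n$ bounded. Then we can capture all targets $C$ with

$$ZC-|Y\cap C|\le h(Z)-\eta n.$$

*Proof.* Choose a bounded integer $L\ge1$ with $|e(Z)|\le L$, $|\beta_i(Z)|\le L$ and $|Y|\le L^2n$. Put $j=\lceil3/\eta\rceil$ and $s=4j^2L^2$. Then $2s\varepsilon\le1$.

Choose an integral class $M$ with

$$e(M)=s,\qquad n-1<h(M)\le n,\qquad\beta_i(M)=j\beta_i(Z)+\delta_i,\quad|\delta_i|\le\tfrac12.$$

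This is possible because the integers $ME_i$ can be prescribed freely, and adding $F$ raises $h$ by one.

Since $(K-M)F<0$, we have $H^2(M)=0$. Riemann–Roch, (1) and (2) give

$$\dim H^0(M)\ge(s+1)(h(M)+1)-\tfrac12s\kappa-\tfrac12\sum_i\beta_i(M)\big(\beta_i(M)-1+2m\big).$$

Each summand is at most $(jL+1)^2\le s$, and $\kappa\le n/4$. So $\dim H^0(M)>3sn/8$.

The ideal $I_Y^j$ has colength $\binom{j+1}2|Y|\le sn/4$. Hence $M\otimes I_Y^j$ has a nonzero section. Its restriction to $C$ has at least $j|Y\cap C|$ zeros, counted with multiplicity.

On the other hand, $0\le s-je(Z)\le2s$, and (1) gives

$$\begin{aligned}MC-j|Y\cap C|&=h(M)+(s-je(Z))h(C)-\sum_i\delta_i\beta_i(C)+j\big(ZC-|Y\cap C|-h(Z)\big)\\&\le n+n+\tfrac n2-3n<0.\end{aligned}$$

So the section vanishes on $C$. ∎

**Corollary 4.** Let $Z$ be bounded with $h(Z)\le-\eta n$. Then we can capture all targets with $ZC\ge0$. If $Z$ is a given effective divisor, we can capture all targets.

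*Proof.* Apply Lemma 3 to $-Z$ with $Y=\emptyset$. If $Z$ is effective, it contains every section with $ZC<0$. ∎

A *foliation* will mean a form $\omega=P\,dx+Q\,dy$, where $P,Q\in\mathbb F[x,y]$ are coprime bounded polynomials and $Q\ne0$. The graph of $f$ is *invariant* if $P(x,f)+Q(x,f)f'=0$.

**Proposition 5.** We can compute at most two foliations, and capture every target that is invariant for none of them.

*Proof.* Put $s=\lceil200n/\kappa\rceil$, which is bounded. Choose an integral class $M$ with

$$e(M)=s,\qquad|\beta_i(M)|\le\tfrac12,\qquad-\eta n-1<h(M)\le-\eta n.$$

Let $\mathcal W=\operatorname{Sym}^2\Omega\otimes M$. On a smooth fibre, $\mathcal W$ is filtered by line bundles of degrees $s$, $s-2$ and $s-4$. So $H^2(\mathcal W)=0$ by Serre duality. Riemann–Roch gives

$$\chi(\mathcal W)=3+K^2-4c_2(\Omega)+\tfrac32M(M+K)=\tfrac32M(M+K)-5n-5.$$

By (1) and (2),

$$M(M+K)\ge s(\kappa-4-2\eta n)-\tfrac34n\ge0.98s\kappa-\tfrac34n.$$

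Therefore

$$\dim H^0(\mathcal W)\ge1.47s\kappa-7n\ge1.4(s+1)\kappa.\tag{4}$$

Write an element of $H^0(\mathcal W)$ as $W_0\,dx^2+W_1\,dx\,dy+W_2\,dy^2$, where the $W_i$ are bounded polynomials. Identify it with the polynomial $W=W_0+W_1y_1+W_2y_1^2$.

By Corollary 4 we may restrict attention to targets with $MC<0$. For these, $\Omega_C^{\otimes2}\otimes M$ has negative degree. Hence $W(x,f,f')=0$ for every $W\in H^0(\mathcal W)$, where $C$ is the graph of $f$. Fix a nonzero $W$.

*Case 1: $W$ is not an irreducible quadratic in $y_1$ over $\mathbb F(x,y)$.* Each irreducible factor of $W$ either lies in $\mathbb F[x,y]$ or has the form $P+Qy_1$. Factors of the first kind capture the sections on which they vanish. There are at most two factors of the second kind, and they are the required foliations.

*Case 2: $W$ is an irreducible quadratic, and some $\widetilde W\in H^0(\mathcal W)$ is not an $\mathbb F(x,y)$-multiple of it.* The resultant of $W$ and $\widetilde W$ in $y_1$ is nonzero. It captures the remaining targets.

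*Case 3: $W$ is an irreducible quadratic, and all elements of $H^0(\mathcal W)$ are multiples of it.* These elements lie in an invertible subsheaf $\mathcal L\subset\mathcal W$ with $\mathcal L\cdot F\le s$. Each twist by $-F$ lowers $\dim H^0(\mathcal L)$ by at most $s+1$. By (4), we may therefore replace $W$ by a nonzero section of $\mathcal L(-jF)$, where $j=\lceil1.3\kappa\rceil$.

The discriminant $W_1^2-4W_0W_2$ is then a section of $2(K+M-jF)$. This bounded class has $h\le-0.6\kappa\le-\eta n$. If the discriminant is nonzero, Corollary 4 captures all targets.

If the discriminant is zero, irreducibility forces $p=2$ and $W_1=0$, and $W_0/W_2$ is not a square. Since $\mathbb F$ is perfect, the form $W_2\,dW_0-W_0\,dW_2$ is nonzero. Differentiating $W_0+W_2f'^2=0$ shows that this form pulls back to zero on each remaining target. Capture the sections on which the gcd of its two coefficients vanishes, and divide by that gcd. The result is either a foliation or a constant multiple of $dx$. In the latter case no target remains. ∎

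## 4. Reduction to tight foliations

Fix a foliation $\omega$. Let $\mathcal O(N)\subset\Omega$ be the saturated invertible subsheaf that it spans. Let $Y$ be the zero scheme of this inclusion, and put $z=|Y|$. The scheme $Y$ is finite and locally defined by two equations.

Wedging with $dx$ defines the effective *tangency divisor*

$$T\sim K+2F-N.$$

It contains every node, since $dx$ vanishes there. In the $(x,y)$-plane, away from the $O_i$, its equation is $Q=0$. Both $Y$ and $T$ can be computed chart by chart by removing a gcd.

Since $z=c_2(\Omega(-N))$, we have

$$z=n+4-N(K-N)=n-KT+T^2-4e(T).\tag{5}$$

Let $C$ be any smooth rational curve on $S$. Call it *invariant* if the map $\mathcal O(N)|_C\to\Omega_C$ is zero; for graphs this is the earlier definition.

* If $C$ is not invariant, then $NC\le-2$.
* If $C$ is invariant, then $\mathcal O(N)|_C$ maps to the conormal bundle of $C$, with zero scheme $Y\cap C$. So $|Y\cap C|=-C^2-NC$.

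For a section, adjunction turns the second statement into

$$TC=|Y\cap C|\le z\qquad\text{if $C$ is an invariant section.}\tag{6}$$

An invariant section is not a component of $T$, because $dx$ is not conormal to a section.

**The class $T$ is bounded.** The form $\omega$ is a section of $\Omega\otimes M'$ for some bounded class $M'$. So $K+2F+M'-T$ is effective. As $F$ and $\gamma+2nF$ are nef, $e(Z)$ and $h(Z)/n$ are bounded for all $0\le Z\le T$.

The two alternatives above give $NE_i\le1$ and $NE_i'\le1$. Hence $TE_i$ and $TE_i'$ are at least $-2$, and their sum is $e(T)$. Thus $T$ is bounded, and so is $z/n$ by (5). Each horizontal divisor $0\le Z\le T$ is also bounded, since $0\le ZE_i\le e(Z)$.

Call $\omega$ *tight* if $h(T)<\eta n$ and every horizontal component $Z$ of $T$ has $h(Z)>-\eta n$.

**Proposition 6.** If $\omega$ is not tight, we can capture all its invariant targets.

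*Proof.* If $h(T)\ge\eta n$, apply Lemma 3 to $T$ and $Y$. By (6), every invariant target satisfies the inequality of that lemma. Otherwise some horizontal component has $h(Z)\le-\eta n$, and Corollary 4 applies. ∎

It remains to deal with tight foliations.

## 5. Numerical constraints on a tight foliation

Exchanging $E_i$ with $E_i'$ for all $i$, and $m$ with $1-m$, preserves $\gamma$, (1) and (2). In both theorems $|m-\frac12|\ge\theta$. So in this section we label the components so that

$$\theta\le m\le\tfrac12-\theta.$$

Call a horizontal effective divisor $Z$ *null* if $e(Z)$ is bounded and $h(Z)/n\approx0$. For a uniformly random index $i$, consider the random variables

$$b_Z=ZE_i\in\{0,\dots,e(Z)\},\qquad\beta_Z=m\,e(Z)-b_Z.$$

A bar denotes the mean. For null $Z$ and $Z'$, equations (1) and (2) give

$$\frac{ZZ'}n\approx-\mathbb E[\beta_Z\beta_{Z'}],\tag{7}$$

$$\frac{KZ}n\approx e(Z)m(1-m)-(1-2m)\bar\beta_Z=e(Z)m^2+(1-2m)\bar b_Z.\tag{8}$$

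A horizontal component is *separable* if its function field is separable over $\mathbb F(x)$. An inseparable component has degree divisible by $p$.

**Lemma 7.** Let $Z$ be a reduced null divisor of degree $f\ge1$. Then

$$0\lesssim\frac{(K+Z)Z}n\lesssim(f-1)\,m\,(2\bar b_Z-fm).$$

If all components of $Z$ are separable, the lower bound $0$ can be replaced by the fraction of nodes that lie on $Z$.

*Proof.* By (7) and (8), the middle term is

$$\approx(f-1)m(2\bar b_Z-fm)-\mathbb E[b_Z(b_Z-1)].$$

This gives the upper bound. Adjunction gives $(K+Z)Z=-2\chi(\mathcal O_Z)\ge-2f$, which is the lower bound.

For the last claim, wedge the conormal map $\mathcal O(-Z)|_Z\to\Omega|_Z$ with $dx$. This gives a section of $\mathcal O(K+Z+2F)|_Z$. By separability it is nonzero on each component, and it vanishes at every node on $Z$. ∎

Now let $\omega$ be tight. Let $T_0$ be the horizontal part of $T$, and put $e=e(T)$. Vertical components have $h\ge\theta$. So tightness gives $|h(Z)|\le(e+1)\eta n$ for all $0\le Z\le T$. This has three consequences.

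* Every divisor $0\le Z\le T_0$ is null.
* The vertical part of $T$ has at most $(e+1)\eta n/\theta$ geometric components, counted with multiplicity. Hence $TZ/n\approx T_0Z/n$ for every bounded class $Z$.
* All but a negligible fraction of the nodes lie on $T_0$.

Write $b=b_{T_0}$ and $\beta=\beta_{T_0}$. The third consequence gives $e\ge1$ and $\bar b\gtrsim1$. From (5), (7) and (8),

$$0\le\frac zn\approx1-\frac{KT_0-T_0^2}n\approx1-em(1-m)+(1-2m)\bar\beta-\mathbb E\beta^2.\tag{9}$$

Substituting $em=\bar b+\bar\beta$ turns this into

$$\bar b\Big(1-\frac{\bar b}e\Big)+\operatorname{Var}b+\Big(1+\frac1e\Big)\bar\beta^2\lesssim1.\tag{10}$$

In particular, $|\bar\beta|\lesssim1$.

**Lemma 8.** The divisor $T_0$ has an inseparable component.

*Proof.* Suppose not. Write $T_0=\Delta+\Theta$, where $\Delta$ is the reduced divisor of $T_0$. Lemma 7 and (9) give

$$\frac{KT_0-T_0^2}n\lesssim1\lesssim\frac{K\Delta+\Delta^2}n.$$

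By (7) and (8), it follows that

$$e(\Theta)m^2+\mathbb E\beta^2+\mathbb E\beta_\Delta^2\lesssim0.$$

So $\Theta=0$ and $\mathbb E\beta^2\approx0$. The first display now gives $em(1-m)\approx1$.

Some index $i$ has $b_i:=T_0E_i\approx em$, and therefore $b_i(e-b_i)\approx e$. Both sides are integers, so they are equal. This says $(b_i-1)(e-b_i-1)=1$. Since $e\ge1$, it forces $b_i=2$ and $e=4$. Then $m\approx\frac12$, a contradiction. ∎

We also need an elementary estimate. For $e\ge4$,

$$\phi_e(w):=(w-1)(3-w)-\frac{w^2}e\ \ge\ \frac\theta{6e}\qquad\text{when }1+\frac1e\le w\le2-\theta.\tag{11}$$

Indeed, $\phi_e$ is concave, $\phi_e(2)\ge0$, and $\phi_e(1+1/e)=(1-3/e-1/e^2)/e\ge1/(6e)$.

## 6. Proof of Theorem 1

After dividing by the column multipliers, the codewords are the evaluations of the polynomials $f$ of degree at most $n-d$. Let $X$ be the surface of lines in $\mathcal O\oplus\mathcal O(n-d)$. Let $O_i=(\alpha_i,y_i)$, where $(y_i)$ is the received word. Take $m=1-\rho$, so that $m^2n=n-d$.

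The graph of $f$ has self-intersection $n-d$ on $X$. If $f$ has $t$ agreements with the received word, then (3) gives $h=m(mn-t)$. So every codeword within distance $(\rho+\varepsilon)n$ gives a target.

The section $C_\infty=\{y=\infty\}$ has self-intersection $-(n-d)$ and contains no $O_i$. By (3) it is null.

By Propositions 5 and 6, it suffices to show that no tight foliation exists. Suppose that one does.

### 6.1 The case $\rho<1/2$

After the exchange of Section 5, we have $m=\rho$ and $C_\infty E_i=1$ for all $i$. Hence, for null $Z$,

$$\frac{ZC_\infty}n\approx(1-m)\bar\beta_Z,\qquad\frac{KC_\infty}n\approx(1-m)^2.\tag{12}$$

Put $w=em=\bar b+\bar\beta$.

**Step 1: $C_\infty$ is invariant.** Otherwise $NC_\infty\le-2$, so $TC_\infty\ge KC_\infty$. By (12), $\bar\beta\gtrsim1-m$, and so $w\gtrsim2-m$. Then (9) gives

$$1\gtrsim w(1-m)+\bar\beta(\bar\beta-1+2m)\gtrsim(2-m)(1-m)+(1-m)m=2(1-m).$$

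This is impossible, because $2(1-m)\ge1+2\theta$.

Thus $C_\infty$ is not a component of $T$, and (12) gives

$$\bar b_Z\lesssim m\,e(Z)\qquad\text{for all }0\le Z\le T_0.\tag{13}$$

In particular, $0\lesssim\bar\beta\lesssim w-1$.

**Step 2: $m$ is negligibly close to $I_e$.** By (6), $TC_\infty\le z$. With (9) and (12), this gives

$$w(1-m)+m\bar\beta+\mathbb E\beta^2\lesssim1.\tag{14}$$

So $1\lesssim w\lesssim1/(1-m)\le2-2\theta$. As $m\le\frac12-\theta$, we get $e\ge3$. If $e=3$, then $m\gtrsim\frac13$ and the claim holds.

Let $e\ge4$. Since $b$ is an integer, $\mathbb E[(b-1)(b-2)]\ge0$. Equivalently,

$$\mathbb E\beta^2\ge(2w-3)\bar\beta+(w-1)(2-w).$$

Inserting this into (14) gives

$$\phi_e(w)+(2w-3+m)\bar\beta\lesssim0.$$

The left side is affine in $\bar\beta$. So the inequality also holds at one of the endpoints $\bar\beta=0$ and $\bar\beta=w-1$.

* At the first endpoint, (11) gives $w\le1+1/e$.
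* At the second, the inequality reads $w(w-1)\lesssim m=w/e$.

In both cases $1\lesssim em\lesssim1+1/e$, which proves the claim.

Since $m$ is $\theta$-far from $\mathcal E_p$, we conclude that $p\nmid e$. We also obtain

$$\tau:=1-(e-1)m\ge\theta^{O(1)}.$$

Indeed, $\tau\ge2\theta$ if $e=3$, and $\tau\gtrsim1/e^2$ if $e\ge4$.

**Step 3: the contradiction.** Write $T_0=T_s+T_{\rm in}$, collecting the separable and the inseparable components. Put $e_s=e(T_s)$. Since $p\nmid e$, we have $e_s\ge1$. By Lemma 8, $e_s\le e-1$.

By (13), the fraction of nodes on $T_{\rm in}$ is $\lesssim(e-e_s)m$. So the fraction of nodes on $T_s$ is

$$\gtrsim1-(e-e_s)m=\tau+(e_s-1)m.$$

Apply Lemma 7 and (13) to the reduced divisor of $T_s$, whose degree is some $f\le e_s$. They show that the same fraction is

$$\lesssim f(f-1)m^2\le(e-1)m\cdot(e_s-1)m\le(e_s-1)m.$$

Hence $\tau\lesssim0$, a contradiction.

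### 6.2 The case $\rho>1/2$

Here $p\ge5$, $m=1-\rho\ge1/p+1/p^2+\theta$, and $C_\infty E_i=0$ for all $i$.

By Lemma 8, $T_0$ has an inseparable component $Z$. So $e\ge e(Z)\ge p$. As $Z\ne C_\infty$, we have $0\le ZC_\infty/n\approx-m\bar\beta_Z$. Therefore

$$\bar b\ge\bar b_Z\gtrsim pm\ge1+\frac1e+\theta.$$

Since $|\bar\beta|\lesssim1$ and $e\ge5$, we also have $\bar b\lesssim e/2+1\le e-\frac32$. On the interval $[\frac32,e-\frac32]$, the function $t(1-t/e)$ is at least $1.05$. So (10) forces $\bar b<\frac32$.

Finally, $\operatorname{Var}b\ge(\bar b-1)(2-\bar b)$, because $b$ is an integer. Then (10) gives $\phi_e(\bar b)\lesssim0$, which contradicts (11). ∎

## 7. Proof of Theorem 2

### 7.1 The surface

We use the decomposition of the error locator employed by Patterson [18]; compare [1, 4]. Every polynomial can be written uniquely as $\Lambda=A^2+xB^2$, and then $\Lambda'=B^2$.

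Let $\Lambda_0=\prod_{y_i=1}(x-\alpha_i)=A_0^2+xB_0^2$. We have

$$\Lambda'\Lambda_0+\Lambda\Lambda_0'=(A_0B+AB_0)^2.$$

So $\Lambda$ solves the key equation exactly when $g\mid A_0B+AB_0$.

Let $\mathcal V\subset\mathcal O^2$ be the subsheaf on $\mathbb P^1$ defined by this congruence. It has degree $-r$, since $A_0$ and $B_0$ are coprime. Its splitting has $l\le r$ and can be computed by linear algebra. Let $X$ be the surface of lines in $\mathcal V$. Let $O_i$ be the point $[A:B]=[\sqrt{\alpha_i}:1]$ over $\alpha_i$. Take $m=\rho$, so that $\kappa=r+\frac12$.

An error pattern of weight $t$ has a squarefree locator that solves the key equation. Its parts $A$ and $B$ are coprime, with maximum degree $a=\lfloor t/2\rfloor$. They define a subbundle $\mathcal O(-a)\subset\mathcal V$, and hence a section of self-intersection $2a-r$ on $X$. This section contains $O_i$ exactly at the error positions. By (3),

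$$h(C)\le\tfrac12(1-2m)(t-mn)+\tfrac14.$$

So it is a target when $t\le(\rho+\varepsilon)n$.

Now consider the curve $A^2+xB^2=0$ on $X$. It contains no fibre; over the roots of $g$, this is because $\Lambda_0$ does not vanish there. So it is integral, and purely inseparable of degree two over the base. At each $O_i$ it is smooth and tangent to the fibre. Its strict transform $D$ therefore has $DE_i=DE_i'=1$, and passes smoothly through every node.

For the section of an error pattern we have $DC=2a+1-t$. By (1) and (3), this gives $h(D)=r+1-\kappa=\frac12$. Thus $D$ is null, with $\beta_D=2m-1$.

### 7.2 A parity condition

Let $\omega=P\,dx+Q\,dy$ be one of the foliations from Proposition 5. Put $\xi=\partial_x+(P/Q)\partial_y$. In characteristic two, $f''=0$ for every $f\in\mathbb F(x)$. So every invariant graph lies in the zero set of

$$\Phi=Q^3\,\xi^2y=Q(P_xQ+PQ_x)+P(P_yQ+PQ_y).$$

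If $\Phi\ne0$, it captures them all.

Suppose $\Phi=0$. Then $Q\mid P^2Q_y$, so $Q\mid Q_y$, and hence $Q_y=0$. Thus $Q\in\mathbb F[x,y^2]$, and every graph has even multiplicity in $T$. The derivation $\xi^2$ kills both $x$ and $y$, so it is zero. The same argument therefore applies in the coordinate $1/y$. Hence **every section has even multiplicity in $T$**.

By Proposition 6, it remains to show that such a foliation is not tight. Suppose that it is.

### 7.3 Excluding tightness

**Step 1: $D$ is a component of $T_0$.** Otherwise $DT_0/n\gtrsim1$, since both curves contain almost all nodes. By (7), this says $(1-2m)\bar\beta\gtrsim1$. That contradicts $|\bar\beta|\lesssim1$.

Write $T_0=D+T_1$, and put

$$e_1=e(T_1),\qquad\mu=\bar b_{T_1},\qquad V=\operatorname{Var}b_{T_1},\qquad w=e_1m-\mu.$$

**Step 2: singular points on $D$.** Restricted to $D$, the map $dx$ has a simple zero at each node and no other zeros. So it spans a line subbundle of $\Omega|_D$ of degree $n-4$. Because $D\le T$, the sheaf $\mathcal O(N)|_D$ maps into this subbundle, with zero scheme $Y\cap D$. Hence

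$$0\le z_D:=|Y\cap D|=n-4-ND\le z.$$

By (7), (8) and (9),

$$\frac{z_D}n\approx1+\frac{(T_0-K)D}n\approx(1-2m)w-(1-6m+6m^2),$$

$$\frac{z-z_D}n\approx\frac{(T_0-K)T_1}n\approx w(1-3m-w)-(1-m)\mu-V.$$

Both left sides are nonnegative. Therefore

$$w\gtrsim w_0:=\frac{1-6m+6m^2}{1-2m}=1-3m-\frac m{1-2m},\tag{15}$$

$$(1-m)\mu+V\lesssim w(1-3m-w).\tag{16}$$

Since $m\le(3-\sqrt3)/6-\theta$, we have $w_0\ge3\theta$. So $T_1\ne0$, and (16) gives $w\lesssim1-3m$.

**Step 3: $T_1$ is an even multiple of a section.** By (15) and (16),

$$(1-m)\mu+V\lesssim\frac{m(1-3m)}{1-2m}\le m(1-m)-2m^3.$$

So $\mu\le m$. As $b_{T_1}$ is an integer, $V\ge\mu(1-\mu)\ge(1-m)\mu$. Substituting this back gives

$$\mu\lesssim\frac m2-m^3.\tag{17}$$

If the reduced divisor of $T_1$ had degree $f\ge2$, Lemma 7 would give

$$0\lesssim(f-1)m(2\mu-fm)\le-m^2,$$

which is impossible. Hence $T_1=e_1Z$ for a section $Z$. By Section 7.2, $e_1$ is even. Write $e_1=2j-4$ with $j\ge3$.

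**Step 4: contradiction under (a).** Since $0\le w\lesssim1-3m$, inequality (16) gives $\mu\lesssim1-3m-w$. Together with (15), this yields

$$1-4m-\frac{2m^2}{1-2m}\lesssim e_1m\lesssim1-3m.$$

In terms of $\nu=1/m$, this says

$$2j-1\lesssim\nu\lesssim2j+\frac2{\nu-2}.$$

If $\nu\ge2j$, the last fraction is at most $1/(j-1)$. So $\rho=m$ is negligibly close to $\mathcal B$, which contradicts (a).

**Step 5: contradiction under (b).** The section $Z$ comes from a subbundle $\mathcal O(-a)\subset\mathcal V$. It therefore gives a nonzero solution $A^2+xB^2$ of the key equation, of degree at most $2a+1$.

The section $Z$ is null, and $\bar b_Z\le\mu/2$. By (3) and (17),

$$\frac{2a-r}n\approx2m\bar b_Z-m^2\lesssim-\frac{m^2}2-m^4.$$

Hence $2a+1\le(d-\rho^2n)/2$, which contradicts (b). ∎

**Remark: the values $\rho=2^{-j}$ must be excluded in (a).** We use the subspace-polynomial argument of [19]. Fix $j\ge2$ and put $m=2^{-j}$. The field $\mathbb F_q$ has at least $q^j/2^{j^2}$ binary subspaces $U$ of codimension $j$. Scale their subspace polynomials $L_U$ so that $L_U'=1$. At least $q/2^{j^2}$ of these linearized polynomials share their top $j-1$ coefficients.

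For two such subspaces, $\deg(L_U-L_{U'})\le2m^2q$. Hence $1/L_U-1/L_{U'}$ vanishes to order at least $2m(1-m)q$ at infinity. Also,

$$\frac1{L_U}=\sum_{i\ge0}\Big(\sum_{u\in U}u^i\Big)x^{-i-1}.$$

So the sets $U\setminus\{0\}$ lie in a single coset of the primitive BCH code with $d=2m(1-m)q-1$. This gives $\Omega(n)$ codewords within distance $mq-1=\rho n+O(1)$ of one word.
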